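\documentclass{amsart}
\usepackage{amssymb, mathtools, fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bp}{\mathbf p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}

\begin{document}

\title{Non-vanishing for Dirichlet Characters of Fixed Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $r\ge3$, a positive proportion of the primitive Dirichlet characters of order $r$ satisfy $L(\frac12,\chi)\ne0$, assuming only the Riemann hypothesis for Dirichlet $L$-functions.
Under the Riemann hypothesis for Hecke $L$-functions, the proportion exceeds $3\%$ for every $r$.
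Over $\F_q(t)$ we obtain $3\%$ unconditionally, whether or not $\F_q$ contains the $r$th roots of unity.
The proofs apply the explicit formula to a test function that depends on the character, and need only Fourier support inside $(-1,1)$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
A conjecture going back to Chowla \cite{C65} predicts that $L(\frac12,\chi)\neq0$ for every primitive Dirichlet character $\chi$.
In the quadratic family, Soundararajan obtained the proportion $7/8$ \cite{S00}, and \"Ozl\"uk and Snyder obtained $15/16$ under the Generalized Riemann hypothesis \cite{OS99}.
Much less is known for characters of a fixed order $r\geq3$.

The earlier results are of two kinds.
Firstly, when the base field contains enough roots of unity, positive proportions are known in families of power residue symbols.
See \cite{DG21,DFDS24} for $r=3$, \cite{CFD26} for $r=4$, \cite{DIPP26} for general $r$, and \cite{DFL25} for function fields.
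Secondly, there are results without the roots of unity, for small $r$.
Baier and Young found $\gg X^{6/7-\epsilon}$ cubic Dirichlet characters of conductor at most $X$ with $L(\frac12,\chi)\ne0$ \cite{BY10}.
Following work of David, Florea and Lal\'in over function fields \cite{DFL21}, Gao and Zhao obtained a positive proportion in cubic and quartic families over $\Q$ under the Generalized Riemann hypothesis \cite{GZ22}.
For Dirichlet characters of order $r\geq5$, we know of no earlier positive proportion, even a conditional one.

In this paper we treat every order.
Let $\cF_r(X)$ denote the set of primitive Dirichlet characters of exact order $r$ and conductor at most $X$, and let $\tau(r)$ be the number of divisors of $r$.

\begin{theorem}\label{thm.main}
Assume the Riemann hypothesis for Dirichlet $L$-functions.
There is an absolute constant $c>0$ such that, for every $r\geq3$,
\begin{equation}
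\liminf_{X\to\infty}\frac{\#\{\chi\in\cF_r(X):L(\frac12,\chi)\neq0\}}{\#\cF_r(X)}\geq c^{\tau(r)}.
\end{equation}
\end{theorem}

A formal proof of the hypothesis in Theorem~\ref{thm.main} was announced by Alp\"oge in November 2026 \cite{A26}.
We have not checked that proof, and so we keep the hypothesis in the statement.
Granting it, the theorem is unconditional.
A stronger hypothesis yields an explicit proportion that does not depend on $r$.

\begin{theorem}\label{thm.explicit}
Fix $r\geq3$, and assume the Riemann hypothesis for the finite order Hecke characters of $\Q(\zeta_d)$, for all $d\mid r$.
If $X$ is sufficiently large, then $L(\frac12,\chi)\neq0$ for more than $3\%$ of the characters $\chi\in\cF_r(X)$.
The same holds among the characters in $\cF_r(X)$ of prime conductor.
\end{theorem}

For example, under this hypothesis more than $3\%$ of cyclic cubic fields have a Dedekind zeta function that is non-zero at $\frac12$.

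\medskip

The usual way to bound vanishing under the Riemann hypothesis is through the $1$-level density.
Our families have unitary symmetry, so Fourier support in $(-\sigma,\sigma)$ bounds the proportion of vanishing by $1/\sigma$.
Orthogonality of characters gives every $\sigma<1$ (cf.\ \cite{CP20}), which just fails to give any information.
In \cite{DG21,DFL25}, the support is pushed beyond $1$ using the theory of Gauss sums.
We show instead that support smaller than $1$ is enough.

To state this precisely, put $\cL=\log X$ and, for a prime $p$, put
\begin{equation}
u_p=\frac{\log p}{\cL},\qquad w_p=\frac{u_p}{\sqrt p}.
\end{equation}
By a \textsl{word} we mean a tuple $\bp=(p_1^{e_1},\dots,p_j^{e_j})$ with $1\le j\leq3$, where $e_i=\pm1$ and the $p_i$ are primes not dividing $r$.
We write
\[
|\bp|=\prod_i p_i,\qquad w(\bp)=\prod_i w_{p_i},\qquad \chi(\bp)=\prod_{e_i=1}\chi(p_i)\prod_{e_i=-1}\overline{\chi}(p_i).
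\]
A word is \textsl{simple} if some prime occurs in it exactly once.
Let $\cW$ be the set of simple words with $|\bp|\leq X^\sigma$.
For a non-empty set $\cF\subset\cF_r(X)$, let $\E$ denote the average over $\chi\in\cF$, and define
\begin{equation}\label{eq.Delta}
\Delta(\cF)=\sum_{\bp\in\cW}w(\bp)\,\big|\E\,\chi(\bp)\big|.
\end{equation}

\begin{theorem}\label{thm.criterion}
Assume the Riemann hypothesis for Dirichlet $L$-functions.
There is an absolute constant $\sigma\in(\frac12,1)$, and for each $r\geq3$ a constant $\epsilon_r>0$, with the following property.
If $X>1/\epsilon_r$ and $\cF\subset\cF_r(X)$ is a non-empty set with $\Delta(\cF)<\epsilon_r$, then $L(\frac12,\chi)\ne0$ for more than $3\%$ of the characters $\chi\in\cF$.
\end{theorem}

The proof of Theorem~\ref{thm.criterion} sums a square $G_\chi^2$ over the zeros, where $G_\chi$ is the square root of the Fej\'er kernel plus a term that is linear in the values $\chi(p)$.
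The function attached to $p$ has its spectrum shortened by $u_p$ at each end.
As a result, only words of size at most $X^\sigma$ occur, and yet the cross term in the explicit formula keeps its full negative size.
Weighting zeros by the square of a Dirichlet polynomial goes back to work on gaps between zeros, such as that of Montgomery and Odlyzko \cite{MO84}.
Moments of the $1$-level statistic were studied by Hughes and Rudnick \cite{HR03}, and Radziwi\l\l{} and Soundararajan combined the $1$-level density with moments of prime sums \cite{RS24}.

To deduce Theorem~\ref{thm.main}, we must bound $\Delta(\cF)$ without the Riemann hypothesis for Hecke characters.
We do this on subfamilies whose conductors have two large prime factors and a third, smaller one.
The large factors give $\Delta(\cF)\ll X^\epsilon$, and the third gives the remaining saving through a zero density estimate.

\medskip

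The paper is arranged as follows.
Section~\ref{s:background} collects facts on Kummer characters and proves the lemmas that we need.
Theorems~\ref{thm.criterion}, \ref{thm.main} and~\ref{thm.explicit} are proved in Sections~\ref{s:criterion}, \ref{s:main} and~\ref{s:explicit}, respectively.
Section~\ref{s:supp} gives an unconditional analogue over $\F_q(t)$, which raises the proportion $e^{-e^{53}}$ recently obtained by Hong for $r=3,4,6$ \cite{H26} to $3\%$.

\section{Background}\label{s:background}
Throughout, $r\geq3$ is fixed, $X$ is large, and $\sigma\in(\frac12,1)$.
Implied constants may depend on $r$, $\sigma$ and $\epsilon$.
We write $N_\chi$ for the conductor of $\chi$, and $\widehat h(v)=\int h(x)e^{-2\pi ixv}dx$.
We also put
\[
\xi_p=\xi_p(\chi)=\chi(p)+\overline\chi(p).
\]
We use two standard consequences of the Riemann hypothesis for a non-principal Dirichlet or Hecke character: the prime number theorem with square root error term, and the Lindel\"of bound \cite[Section~5.7]{IK04}.

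\subsection{Kummer characters}
For a simple word $\bp$, let $n=n(\bp)=\prod p_i^{e_i}\in\Q^\times$.
Let $H=H(\bp)$ be the \textsl{height} of $n$, that is, the product of its numerator and denominator in lowest terms.
At most three primes occur in $n$, their exponents are $\pm1$ or $\pm2$, and at least one exponent is $\pm1$.

Let $d>1$ divide $r$, and let $K_d=\Q(\zeta_d)$.
By Artin reciprocity, the power residue symbol $\fq\mapsto(n/\fq)_d$ is given by a primitive Hecke character $\psi_{n,d}$ of $K_d$ of finite order.
If $p\nmid r$, then $\psi_{n,d}$ is ramified above $p$ exactly when $d\nmid v_p(n)$, and the ramification is tame.
The conductor above the primes dividing $r$ is bounded in terms of $r$.
Hence $\psi_{n,d}$ is non-principal, and its conductor has norm $\ll H^{\phi(d)}$.

For a prime $\ell\nmid r|\bp|$, we have
\begin{equation}\label{eq.Kummer}
\sum_{\substack{\chi\bmod\ell\\ \chi\text{ of order }d}}\chi(\bp)=\sum_{\substack{\fq\subset\mathcal O_{K_d}\\ \mathrm N\fq=\ell}}\psi_{n,d}(\fq).
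\end{equation}
Indeed, both sums are empty unless $\ell\equiv1\bmod d$.
In that case, the symbols $(\cdot/\fq)_d$ for the $\phi(d)$ primes $\fq\mid\ell$ restrict to the $\phi(d)$ characters of order $d$ modulo $\ell$.

We will use two further results.
Finch, Martin and Sebah \cite{FMS10} proved that there is a constant $C_r>0$ such that
\begin{equation}\label{eq.count}
\#\cF_r(x)\sim C_r\,x(\log x)^{\tau(r)-2}.
\end{equation}
Next, let $N(\alpha,U,\psi)$ count the zeros $\beta+i\gamma$ of $L(s,\psi)$ with $\beta\geq\alpha$ and $|\gamma|\leq U$.
For each number field $K$ there is a constant $c_K$ such that, unconditionally,
\begin{equation}\label{eq.density}
\sum_{\psi}N(\alpha,U,\psi)\ll_K(MU)^{c_K(1-\alpha)}\qquad(M,U\geq2,\ \tfrac12\leq\alpha\leq1).
\end{equation}
Here $\psi$ runs over the primitive finite order Hecke characters of $K$ whose conductor has norm at most $M$ (see \cite{W83}, and \cite{BTZ22} for a more general statement).

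\subsection{Lemmas for Theorem~\ref{thm.criterion}}
In this subsection we assume the Riemann hypothesis for Dirichlet $L$-functions, and we take $\chi\in\cF_r(X)$.

\begin{lemma}\label{lem.squares}
For $y\geq2$ and $t\in\mathbb R$, we have
\begin{equation}\label{eq.chi2}
\sum_{p\leq y}\frac{\chi(p)^2\log p}{p^{1+it}}\ll\log\cL+\log(2+|t|).
\end{equation}
Moreover, if $F$ is continuously differentiable on $[0,\frac\sigma2]$, then
\begin{equation}\label{eq.diag}
\sum_{\substack{p\leq X^{\sigma/2}\\ p\nmid r}}w_p^2\,\xi_p^2\,F(u_p)=2\int_0^{\sigma/2}uF(u)\,du+O_F\left(\frac{\log\cL}{\cL}\right).
\end{equation}
\end{lemma}

\begin{proof}
Since $r\geq3$, the character $\chi^2$ is non-principal, and so $\sum_{p\leq v}\chi(p)^2\log p\ll v^{1/2}\log^2(Xv)$.
Put $y_0=(\cL(2+|t|))^8$.
The primes $p\leq y_0$ contribute $O(\log y_0)$ to equation~\eqref{eq.chi2} by Mertens' theorem, and the rest contribute $O(1)$ by partial summation.

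We have $\xi_p^2=2|\chi(p)|^2+2\operatorname{Re}\chi(p)^2$ and $\sum_{p\mid rN_\chi}(\log p)/p\ll\log\cL$.
Mertens' theorem and equation~\eqref{eq.chi2} therefore give, uniformly for $0\leq u\leq1$,
\[
\frac1\cL\sum_{p\leq X^u,\ p\nmid r}\frac{\xi_p^2\log p}{p}=2u+O\left(\frac{\log\cL}{\cL}\right).
\]
Partial summation against $uF(u)$ yields equation~\eqref{eq.diag}.
\end{proof}

\begin{lemma}\label{lem.explicit}
Let $h\geq0$ be an even function such that $\widehat h$ is continuous, piecewise linear, and supported in $[-1,1]$.
If $\frac12+i\gamma$ runs over the non-trivial zeros of $L(s,\chi)$, then
\begin{equation}\label{eq.explicit}
\sum_\gamma h\left(\frac{\gamma\cL}{2\pi}\right)\leq\widehat h(0)-\sum_{p\nmid r}w_p\,\xi_p\,\widehat h(u_p)+O\left(\frac{\log\cL}{\cL}\int_{-\infty}^\infty h(x)\log(2+|x|)\,dx\right).
\end{equation}
The implied constant does not depend on $h$ or $\chi$.
\end{lemma}

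\begin{proof}
Write $\chi(-1)=(-1)^\kappa$ with $\kappa\in\{0,1\}$.
By the explicit formula (see \cite[Theorem~12.13]{MV07}), the left hand side equals
\[
\widehat h(0)\frac{\log(N_\chi/\pi)}{\cL}+\frac1\cL\int h(x)\operatorname{Re}\frac{\Gamma'}{\Gamma}\left(\frac14+\frac\kappa2+\frac{\pi ix}{\cL}\right)dx-\frac2\cL\sum_{m\ge1}\frac{\Lambda(m)\operatorname{Re}\chi(m)}{\sqrt m}\,\widehat h\left(\frac{\log m}{\cL}\right).
\]
The first term is at most $\widehat h(0)$, and the second is absorbed by the error term.
Since $|\widehat h|\leq\widehat h(0)$, the terms with $m=p^k$, where $p\mid r$ or $k\geq3$, contribute $O(\widehat h(0)/\cL)$.
For the squares of primes, we write
\[
\sum_p\frac{\chi(p)^2\log p}{p}\,\widehat h(2u_p)=\int h(x)\sum_{p\leq\sqrt X}\frac{\chi(p)^2\log p}{p^{1+4\pi ix/\cL}}\,dx
\]
and apply equation~\eqref{eq.chi2}.
\end{proof}

\subsection{Lemmas for Theorem~\ref{thm.main}}
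For large $Q$, let $\cP(Q)$ be the set of characters of exact order $r$ whose conductor is a prime in $(Q,2Q]$.
The prime number theorem for the progression $1\bmod r$ gives $\#\cP(Q)\sim Q/\log Q$.
Define
\[
T_Q(\bp)=\frac1{\#\cP(Q)}\sum_{\chi\in\cP(Q)}\chi(\bp).
\]

\begin{lemma}\label{lem.meansquare}
Assume the Riemann hypothesis for Dirichlet $L$-functions.
If $X^{\sigma/2}\leq Q\leq X$, then, for every $\epsilon>0$,
\begin{equation}
\sum_{\bp\in\cW}w(\bp)\,|T_Q(\bp)|^2\ll X^\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
Let $a$ (resp.\ $b$) be the product of the primes in $\bp$ with exponent $1$ (resp.\ $-1$).
Then $\chi(\bp)=\chi(a)\overline\chi(b)$ and $w(\bp)\leq(ab)^{-1/2}$, and each pair $(a,b)$ comes from at most six words.
By positivity we may sum over all pairs of positive integers with $ab\le X^\sigma$.
Opening the square, we obtain the upper bound
\[
\frac6{(\#\cP(Q))^2}\sum_{\chi,\chi'\in\cP(Q)}\ \sum_{ab\leq X^\sigma}\frac{\varrho(a)\overline\varrho(b)}{\sqrt{ab}},\qquad\text{where }\varrho=\chi\overline{\chi'}.
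\]
The terms with $\chi=\chi'$ contribute $\ll X^{\sigma/2}\cL/\#\cP(Q)\ll\cL^2$.
If $\chi\neq\chi'$, then $\varrho$ is non-principal and has modulus at most $4X^2$.
In this case the inner sum is $O(X^\epsilon)$, by Perron's formula and the Lindel\"of bound for $L(s,\varrho)L(s,\overline\varrho)$.
\end{proof}

\begin{lemma}\label{lem.pointwise}
There is a constant $\delta=\delta(r)>0$ such that, unconditionally, for large $Q\leq X$ and all $\bp\in\cW$,
\begin{equation}
|T_Q(\bp)|\ll Q^{-\delta}\cL^2+B(\bp),
\end{equation}
where the numbers $B(\bp)\geq0$ satisfy $\sum_{\bp\in\cW}w(\bp)B(\bp)\ll\cL^{-3/4}$.
\end{lemma}

\begin{proof}
Let $K=K_r$ and $\psi_n=\psi_{n,r}$.
Choose $\delta\in(0,\frac14)$ with $(\phi(r)+4)c_K\delta\leq\frac14$.
Call $n=n(\bp)$, of height $H$, \textsl{exceptional} if $L(s,\psi_n)$ has a zero with $\beta\geq1-\delta$ and $|\gamma|\leq(H\cL)^4$.
Set $B(\bp)=1$ if $n(\bp)$ is exceptional, and $B(\bp)=H(\bp)^{-4}$ otherwise.

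The first claim is trivial if $n$ is exceptional, so suppose that it is not.
For $Q\leq y\leq2Q$ and $1\leq U\leq y$, the truncated explicit formula \cite[Section~5.6]{IK04} reads
\[
\sum_{\mathrm N\mathfrak a\leq y}\Lambda_K(\mathfrak a)\psi_n(\mathfrak a)=-\sum_{|\gamma|\leq U}\frac{y^\rho-1}{\rho}+O\left(\frac{y\cL^2}{U}\right).
\]
Take $U=\min(y,(H\cL)^4)$.
Every zero in the sum has $\beta<1-\delta$, and there are $O(\cL)$ of them in each unit interval.
So the right hand side is $\ll y^{1-\delta}\cL^2+yH^{-4}$.
The ideals whose norm is not prime, and those above the primes dividing $r|\bp|$, contribute $O(y^{1/2}\cL)$ to the left hand side.
Partial summation and equation~\eqref{eq.Kummer} now give $T_Q(\bp)\ll Q^{-\delta}\cL^2+H^{-4}$.

For the second claim, we note that a given $n$ of height $H$ satisfies
\begin{equation}\label{eq.weight}
\sum_{\bp\in\cW,\ n(\bp)=n}w(\bp)\ll\frac{\log H}{\cL\sqrt H}.
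\end{equation}
Indeed, there are $O(1)$ such words with $|\bp|=H$, and each obeys this bound.
Any other such word is a permutation of $(p,p^{-1},p_0^{\pm1})$ with $H=p_0$, and $\sum_{p\leq X}w_p^2\ll1$.
There are $O(1)$ values of $n$ of each height, so the non-exceptional $n$ contribute $O(1/\cL)$.

No non-zero exponent in $n$ is divisible by $r$.
Thus the primes occurring in $n$ are exactly the primes $p\nmid r$ above which $\psi_n$ ramifies, and the map $n\mapsto\psi_n$ is $O(1)$-to-one.
By equation~\eqref{eq.density}, the number of exceptional $n$ with $R<H\leq2R$ is therefore
\[
\ll\big(R^{\phi(r)}(R\cL)^4\big)^{c_K\delta}\leq(R\cL)^{1/4}.
\]
Applying equation~\eqref{eq.weight} and summing over $R=1,2,4,\dots$, we find that the exceptional $n$ contribute $O(\cL^{-3/4})$.
\end{proof}

\section{Proof of Theorem~\ref{thm.criterion}}\label{s:criterion}
We write $\Delta=\Delta(\cF)$, which we may assume is at most $1$, and we put $\mathcal E=\Delta+(\log\cL)/\cL$.
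The constant $\sigma$ will be chosen at the end of the proof.
In this section, $p$ and $p'$ run over the primes up to $X^{\sigma/2}$ that do not divide $r$, and $\ell$ runs over all primes not dividing $r$.

For $0\leq u\leq\frac\sigma2$, put
\[
\lambda(u)=\sigma-2u,\qquad b(u)=\frac{17}{20}-\frac{\lambda(u)}2.
\]
Consider the even step functions
\[
g_0=\frac1\sigma\mathbf 1_{[-\frac\sigma2,\frac\sigma2]},\qquad g_p=b(u_p)\,\mathbf 1_{[-\frac\sigma2+u_p,\frac\sigma2-u_p]},\qquad g_\chi=g_0+\sum_pw_p\,\xi_p\,g_p.
\]
Let $G_\chi=\widehat{g_\chi}$, which is real and even, and let $h_\chi=G_\chi^2$.
Then $\widehat{h_\chi}=g_\chi*g_\chi$, so Lemma~\ref{lem.explicit} applies to $h_\chi$.
We have
\[
G_\chi(0)=1+Y,\qquad\text{where }Y=\sum_pw_p\,\xi_p\,\lambda(u_p)b(u_p).
\]
Let $Z=1$ if $L(\frac12,\chi)=0$, and $Z=0$ otherwise.
All the ordinates $\gamma$ are real, and so
\begin{equation}\label{eq.positivity}
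Z\,(1+Y)^2\leq\sum_\gamma h_\chi\left(\frac{\gamma\cL}{2\pi}\right).
\end{equation}

\subsection{Analysis of the sum over zeros}
We average the three terms on the right hand side of equation~\eqref{eq.explicit} over $\cF$.
The following observation will be used repeatedly.
A product of at most three factors $\xi_{p_i}$ is a sum of at most eight terms $\chi(\bp)$.
Hence any sum of terms $\prod_iw_{p_i}\cdot\E\prod_i\xi_{p_i}$ with bounded coefficients is $O(\Delta)$, provided that in each term $\prod_ip_i\leq X^\sigma$ and some prime occurs exactly once.
All convolutions of two of the functions $g_0,g_p$ are bounded by an absolute constant.

We begin with the error term.
The functions $\widehat{g_0}(x)$ and $\widehat{g_p}(x)$ are $O(1/(1+|x|))$.
Since $pp'\leq X^\sigma$ and $\sum_pw_p^2\ll1$, expanding the square gives $\E\,h_\chi(x)\ll1/(1+x^2)$.
So the error term has average $O(\mathcal E)$.

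Next, consider $\widehat{h_\chi}(0)=\int g_\chi^2$.
The terms that involve a single prime, or two distinct primes, have average $O(\Delta)$.
Since $\int g_p^2=\lambda(u_p)b(u_p)^2$, equation~\eqref{eq.diag} gives
\begin{equation}\label{eq.first}
\E\,\widehat{h_\chi}(0)=\frac1\sigma+2\int_0^{\sigma/2}u\,\lambda b^2\,du+O(\mathcal E).
\end{equation}

Finally, the sum over primes in equation~\eqref{eq.explicit} equals
\begin{equation}\label{eq.three}
\sum_\ell w_\ell\xi_\ell\bigg((g_0*g_0)(u_\ell)+2\sum_pw_p\xi_p\,(g_0*g_p)(u_\ell)+\sum_{p,p'}w_pw_{p'}\xi_p\xi_{p'}\,(g_p*g_{p'})(u_\ell)\bigg).
\end{equation}
These convolutions vanish unless $u_\ell\leq\sigma$, $u_\ell\leq\sigma-u_p$, and $u_\ell\leq\sigma-u_p-u_{p'}$, respectively.
In every term, therefore, the product of the primes is at most $X^\sigma$.
Up to $O(\Delta)$ on average, only the terms $\ell=p$ in the second sum and $\ell=p=p'$ in the third remain.
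The latter contribute $\ll\sum_pw_p^3\ll\cL^{-3}$.
For the former, the translate by $u_p$ of the support of $g_p$ lies in the support of $g_0$, so that
\[
(g_0*g_p)(u_p)=\frac1\sigma\lambda(u_p)b(u_p).
\]
By equation~\eqref{eq.diag}, the average of \eqref{eq.three} is
\begin{equation}\label{eq.second}
\frac4\sigma\int_0^{\sigma/2}u\,\lambda b\,du+O(\mathcal E).
\end{equation}
Combining equations~\eqref{eq.explicit}, \eqref{eq.positivity}, \eqref{eq.first} and~\eqref{eq.second}, we obtain
\begin{equation}\label{eq.S}
\E\,Z(1+Y)^2\leq S(\sigma)+O(\mathcal E),\qquad S(\sigma)=\frac1\sigma-\frac4\sigma\int_0^{\sigma/2}u\,\lambda b\,du+2\int_0^{\sigma/2}u\,\lambda b^2\,du.
\end{equation}

\subsection{Analysis of the weight $1+Y$}
The same observation and equation~\eqref{eq.diag} give
\begin{equation}\label{eq.V}
\E\,Y=O(\mathcal E),\qquad\E\,Y^2=V(\sigma)+O(\mathcal E),\qquad V(\sigma)=2\int_0^{\sigma/2}u\,\lambda^2b^2\,du.
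\end{equation}
Let $z=\E\,Z$ be the proportion of vanishing, so that $\E(Z-z)^2=z(1-z)$.
Two applications of the Cauchy--Schwarz inequality yield
\[
z-\sqrt{z(1-z)\,\E\,Y^2}-|\E\,Y|\ \leq\ \E\,Z(1+Y)\ \leq\ \sqrt{z\,\E\,Z(1+Y)^2}.
\]
Suppose that $z\geq0.97$.
Dividing by $\sqrt z$ and using equations~\eqref{eq.S} and~\eqref{eq.V}, we find that
\begin{equation}\label{eq.contradiction}
\sqrt{0.97}-\sqrt{0.03\,V(\sigma)}\leq\sqrt{S(\sigma)}+O(\mathcal E).
\end{equation}

At $\sigma=1$ we have $2\int_0^{1/2}u\lambda^k\,du=\frac1{2(k+1)(k+2)}$, which equals $\frac1{12},\frac1{24},\frac1{40},\frac1{60}$ for $k=1,2,3,4$.
Since $b^2=\frac{289}{400}-\frac{17}{20}\lambda+\frac14\lambda^2$, it follows that
\[
S(1)=1-\frac1{10}+\frac{149}{4800}=\frac{4469}{4800},\qquad V(1)=\frac5{384}.
\]
Consequently
\[
\sqrt{0.97}-\sqrt{0.03\,V(1)}>0.9848-0.01977>0.965>\sqrt{S(1)}.
\]
The functions $S$ and $V$ are continuous, so we may fix an absolute constant $\sigma\in(\frac12,1)$ for which $\sqrt{0.97}-\sqrt{0.03\,V(\sigma)}>\sqrt{S(\sigma)}$.
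Equation~\eqref{eq.contradiction} is then false once $\mathcal E$ is small in terms of $r$.
Hence $z<0.97$, which proves Theorem~\ref{thm.criterion}.\qed

\section{Proof of Theorem~\ref{thm.main}}\label{s:main}
Let $\sigma$ be as in Theorem~\ref{thm.criterion}, and put $\eta=(1-\sigma)/20<\frac1{40}$.
Choose a character $\chi_0\in\cF_r(X^\eta)$, and powers of two $Q_2,Q_3$ with
\[
X^{\frac12-8\eta}\leq Q_2\leq X^{\frac12-7\eta},\qquad X^{2\eta}\leq Q_3\leq X^{3\eta}.
\]
Put $Q_1=X/(8N_{\chi_0}Q_2Q_3)$, so that $\frac18X^{\frac12+3\eta}\leq Q_1\leq X^{\frac12+6\eta}$.
Define
\begin{equation}
\cF(\chi_0,Q_2,Q_3)=\{\chi_0\chi_1\chi_2\chi_3:\chi_i\in\cP(Q_i)\text{ for }i=1,2,3\}.
\end{equation}
For large $X$, the conductors satisfy $N_{\chi_0}<N_{\chi_3}<N_{\chi_2}<N_{\chi_1}$.
The last three are prime, so all four are pairwise coprime.
Each product is therefore primitive, of exact order $r$, and of conductor at most $X$.
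Moreover, $N_{\chi_1},N_{\chi_2},N_{\chi_3}$ are the three largest prime factors of its conductor, so the product determines its four factors.
In particular, different triples $(\chi_0,Q_2,Q_3)$ give disjoint subsets of $\cF_r(X)$.

\subsection{Analysis of $\Delta(\cF)$}
Let $\cF=\cF(\chi_0,Q_2,Q_3)$.
The average over $\cF$ factors as
\[
\E\,\chi(\bp)=\chi_0(\bp)\,T_{Q_1}(\bp)\,T_{Q_2}(\bp)\,T_{Q_3}(\bp).
\]
We apply Lemma~\ref{lem.pointwise} to $T_{Q_3}$, and use $|T_{Q_1}|,|T_{Q_2}|\leq1$ in the terms involving $B(\bp)$.
This gives
\[
\Delta(\cF)\ll Q_3^{-\delta}\cL^2\sum_{\bp\in\cW}w(\bp)\,|T_{Q_1}(\bp)T_{Q_2}(\bp)|+\cL^{-3/4}.
\]
Since $\frac12-8\eta=\frac\sigma2+2\eta$, both $Q_1$ and $Q_2$ exceed $X^{\sigma/2}$.
By the Cauchy--Schwarz inequality and Lemma~\ref{lem.meansquare} with $\epsilon=\eta\delta$, the remaining sum is $O(X^{\eta\delta})$.
As $Q_3\geq X^{2\eta}$, we conclude that $\Delta(\cF)\ll\cL^{-3/4}$, uniformly in $\chi_0$, $Q_2$ and $Q_3$.
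For large $X$, Theorem~\ref{thm.criterion} thus applies to every one of these families.

\subsection{Counting the characters}
For large $X$ we have $\#\cP(Q_i)\geq Q_i/\cL$, and so
\[
\#\cF(\chi_0,Q_2,Q_3)\geq\frac{X}{8N_{\chi_0}\cL^3}.
\]
There are at least $(\eta\cL)^2$ pairs $(Q_2,Q_3)$.
Put $\theta=\tau(r)-1\geq1$.
By equation~\eqref{eq.count} and partial summation,
\[
\sum_{\chi_0\in\cF_r(X^\eta)}\frac1{N_{\chi_0}}\sim\frac{C_r}{\theta}(\eta\cL)^\theta.
\]
The number of $\chi\in\cF_r(X)$ with $L(\frac12,\chi)\neq0$ is therefore at least
\[
(1+o(1))\,\frac3{100}\cdot\frac{\eta^2X}{8\cL}\cdot\frac{C_r}{\theta}(\eta\cL)^\theta=(1+o(1))\,\frac{3\eta^{\theta+2}}{800\,\theta}\,\#\cF_r(X).
\]
This proves Theorem~\ref{thm.main}, with $c=\eta^2/600$.\qed

\section{Proof of Theorem~\ref{thm.explicit}}\label{s:explicit}
The case $d=1$ of the hypothesis is the Riemann hypothesis for Dirichlet $L$-functions, so Theorem~\ref{thm.criterion} is available.
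Both families in the statement have $\gg X/\cL$ members, and $\sum_{\bp\in\cW}w(\bp)\ll X^{\sigma/2+\epsilon}$.
Since $\sigma<1$, it suffices to prove, for each of the two families $\cF$, that
\begin{equation}\label{eq.orth}
\sum_{\chi\in\cF}\chi(\bp)\ll X^{\frac12+\epsilon}\qquad(\bp\in\cW).
\end{equation}
Let $n=n(\bp)$.
For prime conductors, equation~\eqref{eq.orth} follows from equation~\eqref{eq.Kummer} and the prime number theorem for the non-principal character $\psi_{n,r}$.

Now let $\cF=\cF_r(X)$.
By M\"obius inversion over the divisors $m$ of $r$, it is enough to bound the sum over the primitive characters with $\chi^m$ principal and $N_\chi\leq X$.
Such a character is uniquely a product of characters of the same kind whose conductors are powers of distinct primes.
For $\ell\nmid r$, the only possible non-trivial power of $\ell$ is $\ell$ itself.
For $\ell\mid r$, there are only finitely many possible factors.
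Comparing Euler factors by means of equation~\eqref{eq.Kummer}, we obtain
\[
\sum_{\substack{\chi\text{ primitive}\\ \chi^m\text{ principal}}}\frac{\chi(\bp)}{N_\chi^s}=R(s)\prod_{d\mid m,\ d>1}L(s,\psi_{n,d}).
\]
Here $R(s)$ is an Euler product whose factor at $\ell\nmid r|\bp|$ is $1+O(\ell^{-2\operatorname{Re}s})$, and whose $O(1)$ other factors are bounded for $\operatorname{Re}s\geq\frac12$.
So $R(s)$ is holomorphic and bounded in $\operatorname{Re}s\geq\frac12+\epsilon$, uniformly in $\bp$.
Each $\psi_{n,d}$ is non-principal, and its conductor has norm $\ll X^{\phi(d)}$.
The coefficient of $N^{-s}$ on the left is $O(N^\epsilon)$.
Perron's formula, truncated at height $X$, and the Lindel\"of bound on $\operatorname{Re}s=\frac12+\epsilon$ now give equation~\eqref{eq.orth}.\qed

\section{Supplementary results}\label{s:supp}
Over a function field, the Riemann hypothesis is a theorem of Weil, and the argument becomes unconditional.
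Fix a prime power $q$ coprime to $r$, and let $k$ be the order of $q$ modulo $r$.
For a multiple $D$ of $k$, let $\mathcal C_r(D)$ be the set of primitive Dirichlet characters of $\F_q[t]$ whose conductor is squarefree of degree $D$, and whose component at each prime dividing the conductor has exact order $r$.
If $r$ is prime, then $\mathcal C_r(D)$ contains every primitive character of order $r$ with conductor of degree $D$.
For $r=3,4,6$ and odd $q\equiv-1\bmod r$, these are the families studied in \cite{H26}.
When $q\equiv1\bmod2r$, positive proportions were obtained for related families in \cite{DFL25}, and they tend to zero as $r\to\infty$.

\begin{theorem}\label{thm.ff}
Fix $r\geq3$ and a prime power $q$ coprime to $r$.
If $D$ is a sufficiently large multiple of $k$, then $L(\frac12,\chi)\neq0$ for more than $3\%$ of the characters $\chi\in\mathcal C_r(D)$.
\end{theorem}

\begin{proof}
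Implied constants may now depend on $q$.
Put $X=q^D$, and replace the primes $p\nmid r$ by the monic irreducible polynomials $P$, with $|P|=q^{\deg P}$.
Thus $u_P=\deg P/D$ and $w_P=u_P|P|^{-1/2}$.

We first check the two lemmas used in Section~\ref{s:criterion}.
Weil's theorem gives
\begin{equation}\label{eq.Weil}
\sum_{\deg P=\nu}\nu\,\chi(P)^2\ll\min(q^\nu,Dq^{\nu/2}).
\end{equation}
Together with the prime polynomial theorem, this yields equation~\eqref{eq.diag} as before.
Weil's theorem also gives
\[
L(s,\chi)=(1-q^{-s})^e\prod_{j=1}^m\big(1-e^{i\theta_j}q^{\frac12-s}\big),\qquad e\in\{0,1\},\quad m<D,\quad\theta_j\in\mathbb R.
\]
Taking logarithms, for $\nu\geq1$ we have
\[
\sum_je^{i\nu\theta_j}=-q^{-\nu/2}\Big(e+\sum_{\deg f=\nu}\Lambda(f)\chi(f)\Big),
\]
where $\Lambda(P^a)=\deg P$.
By Poisson summation,
\[
\sum_\gamma h\left(\frac{\gamma\cL}{2\pi}\right)=\frac1D\sum_{\nu\in\mathbb Z}\widehat h\left(\frac\nu D\right)\sum_je^{i\nu\theta_j}.
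\]
Using equation~\eqref{eq.Weil} for the squares of primes, we obtain equation~\eqref{eq.explicit} with the error term $O(\widehat h(0)(\log D)/D)$.
Section~\ref{s:criterion} now applies without change.

The prime conductors alone show that $\#\mathcal C_r(D)\gg X/D$.
It therefore remains to prove equation~\eqref{eq.orth} for $\cF=\mathcal C_r(D)$.
Let $n=n(\bp)\in\F_q(t)^\times$, and let $\psi_n$ be the Kummer character $\mathfrak P\mapsto(n/\mathfrak P)_r$ of $\F_{q^k}(t)$.
Let $J$ be a set of representatives for $(\mathbb Z/r\mathbb Z)^\times/\langle q\rangle$.
If $k\mid\deg P$, then $P$ splits into $k$ primes $\mathfrak P$, and the symbols $(\cdot/\mathfrak P)_r^j$ with $j\in J$ restrict to the $\phi(r)$ characters of order $r$ modulo $P$.
If $k\nmid\deg P$, then there are no such characters, and each prime above $P$ has norm at least $|P|^2$.
Comparing Euler factors, we get
\[
\sum_{D'\geq0}\Big(\sum_{\chi\in\mathcal C_r(D')}\chi(\bp)\Big)q^{-D's}=R(s)\prod_{j\in J}L(s,\psi_n^j),
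\]
where $R(s)$ is holomorphic and uniformly bounded in $\operatorname{Re}s\geq\frac12+\epsilon$.

Since $\bp$ is simple, each $\psi_n^j$ is ramified.
So $L(s,\psi_n^j)$ is a polynomial in $q^{-ks}$ of degree $O(D)$, whose inverse roots have modulus at most $q^{k/2}$.
Their $\nu$th power sum is $\ll\min(q^{k\nu},Dq^{k\nu/2})$.
It follows that $\log|L(s,\psi_n^j)|=o(D)$ on $\operatorname{Re}s=\frac12+\epsilon$, uniformly in $\bp$.
Cauchy's formula on this line gives equation~\eqref{eq.orth}.
\end{proof}

\end{document}
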